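\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ee}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\di}{\diamondsuit}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The rate of convergence of Steiner symmetrization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A23, 52A27; secondary: 52A22, 60D05}
\keywords{Steiner symmetrization, smoothing, parallel set, modulus of continuity, rate of convergence}

\begin{abstract}
Klartag showed that $Cn^4\log^2(1/\ee)$ Steiner symmetrizations suffice to bring a convex body in $\R^n$ within a factor $1\pm\ee$ of a ball, and conjectured that $Cn\log(1/\ee)$ are enough. The conjecture is proved. It is derived from an estimate for arbitrary compact sets and independent, uniformly distributed directions, in which the order $n\log(1/\ee)$ is optimal. As a further consequence, the random Steiner symmetrals of a compactly supported Lipschitz function converge uniformly at an exponential rate. The proof uses the smoothing property of Steiner symmetrization to pass repeatedly from integral to pointwise information along a chain of parallel sets.
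\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Gross \cite{Gro} states that if $K\subset\R^n$ is a convex body with the same volume as the unit ball $B^n$ and $0<\ee\le1/2$, there are directions $u_1,\dots,u_m$ such that
\begin{equation}\label{intro1}
(1-\ee)B^n\subset S_{u_m}\cdots S_{u_1}K\subset(1+\ee)B^n.
\end{equation}
Here $S_u$ is Steiner symmetrization with respect to $u^\perp$, which slides each chord parallel to $u$ along its line until its midpoint lies in $u^\perp$. Precise definitions are given in Sections~\ref{prelim} and~\ref{properties}. Let $N(n,\ee)$ be the least $m$ that suffices for all such $K$, the directions being allowed to depend on $K$.

The first estimate of $N(n,\ee)$, due to Hadwiger \cite{Had}, grows faster than exponentially with $n$. Bourgain, Lindenstrauss, and Milman \cite{BLM} showed that $Cn\log n$ symmetrizations place $K$ between two concentric balls whose radii have bounded ratio, and Klartag and Milman \cite{KM} reduced this number to $3n$. (Throughout, $C$ denotes an absolute constant.) Klartag \cite{Kla} proved that $Cn\log(1/\ee)$ Minkowski symmetrizations achieve the analog of \eqref{intro1}, and deduced that $N(n,\ee)\le Cn^4\log^2(1/\ee)$. This is the best earlier bound known to us. He conjectured that
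\begin{equation}\label{intro2}
N(n,\ee)\le Cn\log(1/\ee).
\end{equation}
We prove \eqref{intro2} in Corollary~\ref{convex}.

A parallel line of research concerns the map $T_m=S_{u_m}\cdots S_{u_1}$ when the directions are independent and uniformly distributed. Almost sure convergence was established by Mani-Levitska \cite{Man} for convex bodies and by Van Schaftingen \cite{VS} and Vol\v{c}i\v{c} \cite{Vol} for more general sets and for functions. Coupier and Davydov \cite{CD} obtained a rate of the form $e^{-c(n)\sqrt m}$ for convex bodies. For measurable sets and H\"older continuous functions, Burchard and Fortier \cite{BF} found bounds that decay like a power of $m$. These results leave open whether the convergence is exponential.

Our main result, Theorem~\ref{main}, answers this question and needs no convexity. Write $r(A)$ for the radius of a ball with the volume of $A$. If $A\subset B^n$ is compact and $m\ge Cn\log(1/\ee)$, then with probability at least $1-\ee$,
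\begin{equation}\label{intro3}
T_mA\subset\bigl(r(A+\ee B^n)+\ee\bigr)B^n\quad\text{and}\quad\{x:\|x\|\le r(A)-\ee\}\subset T_m(A+\ee B^n).
\end{equation}
Example~\ref{sharp} shows that the order $n\log(1/\ee)$ cannot be improved here. In Corollary~\ref{functions} we deduce that if $f\ge0$ is supported in $B^n$ and has Lipschitz constant $1$, then
$$\E\|T_mf-f^\#\|_\infty\le4e^{-m/(Cn)},$$
where $f^\#$ is the symmetric decreasing rearrangement of $f$.

The guiding idea comes from the work of Bianchi, Gardner, Gronchi, and Kiderlen \cite{BGGK} on the P\'olya-Szeg\H{o} inequality. Following Sarvas \cite{Sar} and Brock and Solynin \cite{BS}, they study monotonic, measure-preserving maps $\di$ that are \emph{smoothing}, meaning that
\begin{equation}\label{intro4}
(\di A)+dB^n\subset\di(A+dB^n).
\end{equation}
They show that \eqref{intro4} amounts to reducing the modulus of continuity \cite[Corollary~4.12]{BGGK}, and they obtain gradient inequalities by applying it to all the horizontal sections of a subgraph and integrating \cite[Lemmas~5.2 and~5.3]{BGGK}. We too apply \eqref{intro4} to a whole family of level sets at once, namely to a chain of parallel sets of $A$, but we integrate along rays. By \eqref{intro4}, consecutive members of the chain remain separated however often they are symmetrized. An integral estimate for one member therefore gives an estimate for the next on each individual sphere, and this estimate holds at all later times (Lemma~\ref{density}). Qualitative uses of parallel sets, to pass from convergence in measure to Hausdorff convergence, can be found in \cite{BF,Vol}.

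Two more ingredients are needed. Theorem~\ref{inertia} says that on average one symmetrization multiplies the excess moment of inertia by at most $1-1/n$, a factor that is best possible. With a single application of \eqref{intro4}, this already gives \eqref{intro3} for $m$ of order $n^2\log(1/\ee)$. The extra factor $n$ arises because a ball of radius $\ee$ has relative volume $\ee^n$. It is removed by Lemma~\ref{onestep}, which shows that a defect occupying at most a fraction $e^{-L}$ of each sphere decays at the faster rate $\min\{1,L/n\}$. Combining the two lemmas, we can square the size of the defect with $Cn$ symmetrizations, and $C\log(1/\ee)$ repetitions complete the proof. This doubling of exponents is modeled on spectral profile bounds for Markov chains; see \cite{GMT}.

We have not tried to optimize the constants. Nor do we claim that \eqref{intro2} is of optimal order when the directions are chosen to suit $K$.

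\section{Preliminaries}\label{prelim}

We assume that $n\ge2$. The origin is denoted by $o$, the Euclidean norm by $\|\cdot\|$, and the closed ball with center $x$ and radius $r$ by $B(x,r)$. Let $\sigma$ be the uniform probability measure on $S^{n-1}$. Volume is normalized by $V=\cH^n/\kappa_n$, where $\kappa_n=\cH^n(B^n)$. Thus $r(A)=V(A)^{1/n}$, and we put $A^\#=r(A)B^n$. The value of $C$ may change from one occurrence to the next.

Besides the Brunn-Minkowski inequality \cite[Section~7.1]{Sch}, we require three known results. The first is a case of the Brascamp-Lieb-Luttinger inequality \cite{BLL}.

\begin{prop}\label{BLL}
If $f_1,\dots,f_k$ are nonnegative measurable functions on $\R^n$ that vanish at infinity and $a_j,b_j\in\R$, then
$$\int_{\R^n}\int_{\R^n}\prod_{j=1}^kf_j(a_jx+b_jz)\,dx\,dz\le\int_{\R^n}\int_{\R^n}\prod_{j=1}^kf_j^\#(a_jx+b_jz)\,dx\,dz.$$
\end{prop}

The second is a case of Nelson's hypercontractive inequality \cite{Nel}.

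\begin{prop}\label{Nelson}
Let $X$ and $X'$ be jointly Gaussian standard normal vectors in $\R^n$ with $\E X_iX_j'=q\delta_{ij}$, where $0\le q<1$. If $E\subset\R^n$ is a Borel set, then
$$\PP(X\in E,\ X'\in E)\le\PP(X\in E)^{2/(1+q)}.$$
\end{prop}

The third is the theorem of Klartag and Milman \cite{KM}. It is used only in Corollary~\ref{convex}.

\begin{prop}\label{KM}
There are absolute constants $0<c_1\le1\le c_2$ such that each convex body $K\subset\R^n$ with $V(K)=1$ is transformed by $3n$ suitable Steiner symmetrizations into a convex body $K'$ with $c_1B^n\subset K'\subset c_2B^n$.
\end{prop}

\section{Properties of Steiner symmetrization}\label{properties}

Let $A\subset\R^n$ be compact and let $u\in S^{n-1}$. For $y\in u^\perp$, put $\ell_A(y,u)=\cH^1(A\cap(y+\R u))$. Then
$$S_uA=\{y+tu: y\in A|u^\perp,\ |t|\le\ell_A(y,u)/2\},$$
where $A|u^\perp$ is the orthogonal projection of $A$ on $u^\perp$. The set $S_uA$ is compact. The map $S_u$ preserves inclusion and volume, commutes with dilations about $o$, and takes $B(x,r)$ to $B(x|u^\perp,r)$. In particular, it fixes balls centered at $o$.

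From now on, $\di$ denotes any finite composition of Steiner symmetrizations, while $T_m=S_{u_m}\cdots S_{u_1}$, where $u_1,u_2,\dots$ are independent with distribution $\sigma$. Expectations involving $S_u$ are taken over $u$ with distribution $\sigma$.

The next two lemmas are well known. The first is the smoothing property, in the pointwise form that we need.

\begin{lem}\label{smoothing}
If $E$ and $E'$ are compact, $d>0$, and $E+dB^n\subset E'$, then $(\di E)+dB^n\subset\di E'$.
\end{lem}

\begin{proof}
By induction, we may assume that $\di=S_u$. Let $y+tu\in S_uE$ and $y'+t'u\in dB^n$, where $y,y'\in u^\perp$. The section of $E'$ over $y+y'$ contains the sum of the nonempty section of $E$ over $y$ and a segment of length $2|t'|$. Hence it is nonempty, and its measure is at least $\ell_E(y,u)+2|t'|\ge2|t+t'|$.
\end{proof}

\begin{lem}\label{bathtub}
Let $A$ be compact and let $\psi$ be a locally integrable, non-decreasing function of $\|x\|$. If $\chi:\R^n\to[0,1]$ is measurable, has bounded support, and has the same integral as $1_A$ over each line parallel to $u$, then
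$$\int_{S_uA}\psi\,dV\le\int_{\R^n}\chi\psi\,dV.$$
In particular, $\int_A\psi\,dV$ does not increase under Steiner symmetrization.
\end{lem}

\begin{proof}
On the line $y+\R u$, where $y\in u^\perp\setminus\{o\}$, let $\psi_0$ be the value of $\psi$ at $y+(\ell_A(y,u)/2)u$. Then $(\chi-1_{S_uA})(\psi-\psi_0)\ge0$ almost everywhere on this line. Integrate along the line and then over $y$.
\end{proof}

\section{Decay of the moment of inertia}

For a compact set $A$ with $r=r(A)$, define
\begin{equation}\label{defI}
I(A)=\int_A\|x\|^2\,dV-\int_{A^\#}\|x\|^2\,dV=\int_{A\triangle A^\#}\bigl|\|x\|^2-r^2\bigr|\,dV.
\end{equation}

\begin{lem}\label{volume}
If $r=r(A)>0$ and $v=r^{-n}V(A\setminus A^\#)=r^{-n}V(A^\#\setminus A)$, then $v^2\le nr^{-n-2}I(A)$.
\end{lem}

\begin{proof}
Among subsets of $A^\#$ of volume $vr^n$, the integral of $r^2-\|x\|^2$ is least for the outermost shell. Since $1-s^{2/n}\ge2(1-s)/n$ for $0\le s\le1$,
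$$I(A)\ge r^{n+2}\int_{1-v}^1(1-s^{2/n})\,ds\ge r^{n+2}v^2/n.\qedhere$$
\end{proof}

The inequality for third powers of X-rays in the following proof is known; see Baernstein and Loss \cite{BL}. We include its short derivation.

\begin{thm}\label{inertia}
If $A\subset\R^n$ is compact, then
$$\E\,I(S_uA)\le\left(1-\frac1n\right)I(A),$$
with equality when $A$ is a ball with any center.
\end{thm}

\begin{proof}
Let $Q(A)=\E\int_{u^\perp}\ell_A(y,u)^3\,dy$. Symmetrization does not change the integral of $\|x\|^2-(x\cdot u)^2$, and the integral of $t^2$ over $[-\ell/2,\ell/2]$ is $\ell^3/12$. As $\E(x\cdot u)^2=\|x\|^2/n$, we get
$$\E\int_{S_uA}\|x\|^2\,dV=\left(1-\frac1n\right)\int_A\|x\|^2\,dV+\frac{Q(A)}{12\kappa_n}.$$
Subtracting the same identity for $A^\#$, we see that it suffices to prove $Q(A)\le Q(A^\#)$.

Write three points on a line as $x$, $x+su$, and $x+\tau su$. Then
\begin{align*}
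Q(A)&=\E\int_\R\int_{\R^n}\int_\R1_A(x)1_A(x+su)1_A(x+\tau su)\,|s|\,ds\,dx\,d\tau\\
&=\frac2{n\kappa_n}\int_\R\int_{\R^n}\int_{\R^n}1_A(x)1_A(x+z)1_A(x+\tau z)\,\|z\|^{2-n}\,dz\,dx\,d\tau.
\end{align*}
The last factor is absent if $n=2$ and equals its own rearrangement if $n\ge3$. Proposition~\ref{BLL}, applied for each $\tau$, gives $Q(A)\le Q(A^\#)$. Equality holds for balls because $Q$ is translation invariant.
\end{proof}

\section{Sets that meet spheres in small subsets}\label{small}

In this section $n\ge3$. By a \emph{random pair at angle $\alpha$}, we mean the image, under a Haar-distributed orthogonal map, of a fixed pair of unit vectors at angle $\alpha$. The next lemma compares a small angle with a larger one by joining points with a chain of small steps, a device used in Gaussian space by Kindler and O'Donnell \cite{KO}.

\begin{lem}\label{expansion}
Let $0<\alpha\le\pi/2$, let $L\ge1$, and let $(\theta,\theta')$ be a random pair at angle $\alpha$. If $F,F'\subset S^{n-1}$ are Borel sets and $\sigma(F)\le e^{-L}$, then
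$$\PP\bigl(1_F(\theta)\ne1_{F'}(\theta')\bigr)\ge\frac16\min\{1,\alpha\sqrt L\}\,\sigma(F).$$
\end{lem}

\begin{proof}
Call the left-hand side $D$. It is unchanged if $F$ and $F'$ are interchanged.

If two unit vectors make an angle $\beta\le2\alpha$, there is a third at angle $\alpha$ from both. Indeed, since $n\ge3$, we can move from the midpoint of an arc joining them to a unit vector orthogonal to that arc, and their common angle with the moving point runs from $\beta/2$ to $\pi/2$. It follows that two unit vectors at any angle $\beta$ can be joined by a chain of $2\lceil\beta/(2\alpha)\rceil\le2+\beta/\alpha$ steps, each of angle exactly $\alpha$. Apply a Haar-distributed orthogonal map to the chain, and evaluate $1_F$ and $1_{F'}$ alternately at its points. The number of steps is even, so for a random pair $(\xi,\xi')$ at angle $\beta$,
\begin{equation}\label{chain}
\PP\bigl(1_F(\xi)\ne1_F(\xi')\bigr)\le(2+\beta/\alpha)D.
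\end{equation}

Now take $X$ and $X'$ as in Proposition~\ref{Nelson} with $q=1-1/L$. Let $\xi=X/\|X\|$ and $\xi'=X'/\|X'\|$, and let $\beta$ be the angle between them. Given $\beta$, they form a random pair at angle $\beta$, and their first coordinates have opposite signs with probability $\beta/\pi$. The unconditional probability of this event is $(\arccos q)/\pi$. Hence $\E\beta=\arccos q\le2/\sqrt L$.

Proposition~\ref{Nelson}, applied to the cone over $F$, yields
$$\PP(\xi\in F,\ \xi'\in F)\le\sigma(F)^{1+1/(2L)}\le e^{-1/2}\sigma(F).$$
Averaging \eqref{chain} over $\beta$, we obtain
$$\frac34\sigma(F)\le2(1-e^{-1/2})\sigma(F)\le\left(2+\frac2{\alpha\sqrt L}\right)D,$$
and the result follows.
\end{proof}

Fix a radius $r>0$. We shall measure the part of a compact set $A$ outside $rB^n$ (the \emph{outer case}) and the part of its complement inside $rB^n$ (the \emph{inner case}). To treat the two together, put
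$$\begin{array}{llll}
a=1,&G_A=A,&W=(0,\infty),&\text{in the outer case,}\\
a=-2,&G_A=\R^n\setminus A,&W=(0,8],&\text{in the inner case.}
\end{array}$$
For $w>0$, let $\rho(w)=r(1+w)^{a/n}$. Define $w(x)$ by $\rho(w(x))=\|x\|$ when this is possible, and let $w(x)=0$ otherwise. Set
$$g_A(w)=\sigma(\{\theta:\rho(w)\theta\in G_A\})\quad\text{and}\quad\mu(w)=|a|(1+w)^{a-1}.$$
The \emph{defect} of $A$ at radius $r$ is
\begin{equation}\label{defJ}
J(A)=r^{-n}\int_{G_A}w(x)\,dV=\int_0^\infty w\,g_A(w)\mu(w)\,dw.
\end{equation}
It is finite. In both cases it has the form $\mathrm{const}+\int_A\psi\,dV$ with $\psi$ as in Lemma~\ref{bathtub}, so
\begin{equation}\label{monotone}
J(\di A)\le J(A).
\end{equation}

\begin{lem}\label{onestep}
There is an absolute constant $0<c_0<1$ such that if $L\ge1$, $A$ is compact, and $g_A(w)\le e^{-L}$ for all $w\in W$, then in either case
$$\E\,J(S_uA)\le\bigl(1-c_0\min\{1,L/n\}\bigr)J(A).$$
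\end{lem}

\begin{proof}
Let
$$\gamma=\frac1{12}\min\{1,\sqrt{L/n}\}\quad\text{and}\quad\lambda=\frac\gamma{10}\le\frac1{120}.$$
For $\rho=\rho(w)$, write $\rho'=\rho((1-\lambda)w)$, and regard $\rho'$ as a function of $\rho$. Then $|\log(\rho'/\rho)|\le2/(119n)$, and consequently
\begin{equation}\label{radii}
\left|\frac{\rho'^2}{\rho^2}-1\right|\le\frac1{25n}.
\end{equation}
Moreover,
$$\frac{d\log\rho'}{d\log\rho}=\frac{(1-\lambda)(1+w)}{1+(1-\lambda)w}\ge1-\lambda.$$

We first construct a transfer of mass along lines parallel to a fixed $u$. Let $Z_u$ be the set of points $x=y+tu$, $y\in u^\perp$, such that $w(x)>0$ and
\begin{equation}\label{window}
\frac1{2\sqrt n}\le\frac t{\|x\|}\le\frac1{\sqrt n}.
\end{equation}
Each line parallel to $u$ meets $Z_u$ in an interval. For $x\in Z_u$ with $\|x\|=\rho$, let $x'=y-t'u$, where $t'>0$ is determined by $\|x'\|=\rho'$. This is possible since $t'^2=t^2+\rho'^2-\rho^2$, and by \eqref{radii} and \eqref{window}, $|t'^2-t^2|\le4t^2/25$. In particular, $0.91\le t'/t\le1.08$, and for fixed $y$,
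\begin{equation}\label{jacobian}
\frac{dt'}{dt}=\frac t{t'}\,\frac{\rho'^2}{\rho^2}\,\frac{d\log\rho'}{d\log\rho}\ge\frac12.
\end{equation}
Both $t/\rho$ and $t'/\rho'$ are less than $1/\sqrt2$. Therefore the angle between $x$ and $x'$,
$$\alpha=\arcsin(t/\rho)+\arcsin(t'/\rho'),$$
lies in $[1/(2\sqrt n),\pi/2]$. It depends only on $\rho$ and $t/\rho$.

Let $U_u=\{x\in Z_u:x\in G_A,\ x'\notin G_A\}$. Subtract $\frac121_{U_u}$ from $1_{G_A}$, and add the density of the image of this mass under $x\mapsto x'$. By \eqref{jacobian}, the added density is at most $1$, and it vanishes on $G_A$. The resulting function $\chi$ thus takes values in $[0,1]$, and no mass has been moved from one line to another. Apply Lemma~\ref{bathtub} to $\chi$ in the outer case and to $1-\chi$ in the inner case. Since $w(x)-w(x')=\lambda w(x)$, we get
\begin{equation}\label{drop}
J(A)-J(S_uA)\ge\frac\lambda2\,r^{-n}\int_{U_u}w(x)\,dV.
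\end{equation}

Next we average over $u$. Let $\theta$ and $u$ be independent with distribution $\sigma$, and let
$$p=\PP\left(\frac1{2\sqrt n}\le\theta\cdot u\le\frac1{\sqrt n}\right).$$
This number is positive for each $n$ and has a positive limit as $n\to\infty$, so $p\ge p_0$ for an absolute constant $p_0>0$. Fix $w>0$, put $x=\rho(w)\theta$, and condition on a value of $\theta\cdot u$ in this range. By rotation invariance, $(\theta,x'/\|x'\|)$ is then a random pair at angle $\alpha$. If $D$ is the conditional probability that exactly one of $x$ and $x'$ belongs to $G_A$, then the conditional probability that $x\in U_u$ is
$$\frac12\bigl(D+g_A(w)-g_A((1-\lambda)w)\bigr).$$
Lemma~\ref{expansion} gives $D\ge\gamma g_A(w)$ when $w\in W$. Hence \eqref{drop} implies that
\begin{align*}
J(A)-\E J(S_uA)&\ge\frac{\lambda p}4\int_0^\infty w\bigl((\gamma1_W(w)+1)g_A(w)-g_A((1-\lambda)w)\bigr)\mu(w)\,dw\\
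&=\frac{\lambda p}4\int_0^\infty\bigl(\gamma1_W(w)+1-\Theta(w)\bigr)w\,g_A(w)\mu(w)\,dw,
\end{align*}
where, after a change of variable,
$$\Theta(w)=\frac{\mu(w/(1-\lambda))}{(1-\lambda)^2\mu(w)}.$$

As $\mu$ is non-increasing, $\Theta\le(1-\lambda)^{-2}\le1+3\lambda$. So for $w\in W$, the first factor in the last integrand is at least $\gamma-3\lambda\ge\lambda/2$. If $w\notin W$, we are in the inner case with $w>8$, and
$$\Theta(w)=(1-\lambda)\left(1-\frac\lambda{1+w}\right)^{-3}\le\frac{1-\lambda}{1-\lambda/3}\le1-\frac\lambda2.$$
The factor is therefore at least $\lambda/2$ for every $w>0$. We conclude that $J(A)-\E J(S_uA)\ge p_0\lambda^2J(A)/8$, which proves the lemma with $c_0=p_0/(8\cdot120^2)$.
\end{proof}

\section{Smoothing and the rate of convergence for compact sets}

In the lemmas of this section, $0<\ee\le10^{-3}$, and we use the abbreviations
$$\eta=\ee^2,\qquad M=\log(1/\eta),\qquad L_0=\max\{6M,\eta^3n\},\qquad N=\lceil6M\rceil.$$
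Then $(N+2)\eta\le\ee$ and $6M\le1/\eta$. In particular, either $L_0=\eta^3n$, or else $L_0=6M$ and $n\le\eta^{-4}$.

\begin{lem}\label{start}
Let $E\subset2B^n$ be compact with $r=r(E)\ge\ee$, and let $m\ge34nM$. With probability at least $1-\eta$,
\begin{equation}\label{starteq}
I(T_mE)\le\eta^{31}r^{n+2}.
\end{equation}
If \eqref{starteq} holds and $n\le\eta^{-4}$, then
$$V(T_mE\setminus E^\#)=V(E^\#\setminus T_mE)\le\eta^{13}r^n.$$
\end{lem}

\begin{proof}
We have $I(E)\le4r^n\le\eta^{-2}r^{n+2}$, so $\E I(T_mE)\le\eta^{32}r^{n+2}$ by Theorem~\ref{inertia}. Now use Markov's inequality and Lemma~\ref{volume}.
\end{proof}

In the next four lemmas $n\ge3$, and in the inner case $r\le1$. Call a pair $(E,E')$ of compact subsets of $2B^n$ \emph{nested} if $E'+\eta B^n\subset E$ in the outer case, or if $E+\eta B^n\subset E'$ in the inner case. Either way, this says that $G_{E'}+\eta B^n\subset G_E$, so $J(E')\le J(E)$. By Lemma~\ref{smoothing}, if $(E,E')$ is nested, then so is $(\di E,\di E')$.

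\begin{lem}\label{density}
If $(E,E')$ is nested, then for every $\di$ and every $w\in W$,
$$g_{\di E'}(w)\le\eta^{-3}J(E).$$
\end{lem}

\begin{proof}
Suppose that $\rho(w)\theta\in G_{\di E'}$. Then $\rho(w)\le2$. If $w\le w'\le w+\eta/4$, then $|\log(\rho(w')/\rho(w))|\le\eta/6$, and hence $|\rho(w')-\rho(w)|\le\eta$. Since $(\di E,\di E')$ is nested, $\rho(w')\theta\in G_{\di E}$. Thus $g_{\di E}(w')\ge g_{\di E'}(w)$ for all these $w'$. We also have $\mu(w')\ge1/500$, because $w'\le9$ in the inner case. By \eqref{defJ} and \eqref{monotone},
$$J(E)\ge J(\di E)\ge\frac{g_{\di E'}(w)}{500}\int_w^{w+\eta/4}w'\,dw'\ge\frac{\eta^2}{16000}\,g_{\di E'}(w).$$
As $\eta\le10^{-6}$, the lemma follows.
\end{proof}

\begin{lem}\label{doubling}
Suppose that $(E_j,E_{j+1})$ is nested for $j=0,\dots,N-1$, and that $J(E_0)\le e^{-L_0}$. If $m\ge CnM$, then $J(T_mE_N)\le\eta^{4n}$ with probability at least $1-2\eta$.
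\end{lem}

\begin{proof}
We divide the symmetrizations into rounds. Suppose that at the beginning of a round, the current images $E$ of $E_j$ and $E'$ of $E_{j+1}$ satisfy $J(E)\le e^{-L}$, where $L\ge L_0$. By Lemma~\ref{density}, every later image of $E'$ satisfies
$$g_{\di E'}(w)\le e^{3M-L}\le e^{-L/2}\quad\text{for }w\in W.$$
Lemma~\ref{onestep} can therefore be applied at every step. Conditionally on the past, after $k$ further steps we have
\begin{equation}\label{round}
\E\,J(T_kE')\le\exp\left(-c_0k\min\left\{1,\frac L{2n}\right\}\right)e^{-L}.
\end{equation}

If $L<2n$, take $k=\lceil4n/c_0\rceil$. Then the right-hand side is at most $e^{-3L}$, so $J(T_kE')\le e^{-2L}$ except with probability at most $e^{-L}$. We begin the next round with $j+1$ and $2L$ in place of $j$ and $L$.

Since $L_0\ge\eta^3n$, we reach $L\ge2n$ after at most $\log_2(2\eta^{-3})+1\le5M$ rounds. One final round, with $k=\lceil(4n+1)M/c_0\rceil$, then gives $J(T_kE')\le\eta^{4n}$ except with probability at most $\eta$, by \eqref{round}.

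At most $N$ rounds and $CnM$ steps have been used, and the probability of a failure is at most $\sum_{i\ge0}e^{-2^iL_0}+\eta\le2\eta$. The defect does not increase with $j$ or with further symmetrizations, so the proof is complete.
\end{proof}

It remains to arrange that $J(E_0)\le e^{-L_0}$. In the inner case, this is done by concentration of measure, in the form derived from the Brunn-Minkowski inequality by Arias-de-Reyna, Ball, and Villa \cite{ABV}.

\begin{lem}\label{inner}
Let $A\subset B^n$ be compact with $r=r(A)\ge\ee$, let $E_0=A+\eta B^n$, and let $J$ be the inner defect at radius $r$. If $m\ge34nM$, then $J(T_mE_0)\le e^{-L_0}$ with probability at least $1-\eta$.
\end{lem}

\begin{proof}
By Lemma~\ref{start}, we may assume that \eqref{starteq} holds for $E=A$. Let $H=rB^n\setminus T_mE_0$ and $v=r^{-n}V(H)$. Since $w(x)\le(r/\|x\|)^{n/2}$,
$$J(T_mE_0)\le\int_0^vs^{-1/2}\,ds=2\sqrt v.$$
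If $L_0=6M$, Lemma~\ref{start} gives $v\le\eta^{13}$, and so $2\sqrt v\le\eta^6=e^{-L_0}$.

Suppose that $L_0=\eta^3n$. Let $\delta=\eta^2/16$ and $P=T_mA\cap(r+\delta)B^n$. By \eqref{defI}, $V(T_mA\setminus P)\le I(T_mA)/\delta^2\le r^n/2$, so $V(P)\ge r^n/2$. By Lemma~\ref{smoothing}, if $x\in P$ and $z\in H$, then $\|x-z\|\ge\eta$. The parallelogram law yields
$$\left\|\frac{x+z}2\right\|^2\le\frac{(r+\delta)^2+r^2}2-\frac{\eta^2}4\le r^2-\frac{\eta^2}8.$$
The Brunn-Minkowski inequality, applied to $P$ and compact subsets of $H$, now gives
$$V(P)V(H)\le(r^2-\eta^2/8)^n\le r^{2n}e^{-n\eta^2/8}.$$
Hence $2\sqrt v\le3e^{-n\eta^2/16}\le3e^{-2L_0}\le e^{-L_0}$.
\end{proof}

In the outer case, mass far from the origin must first be drawn in. This requires a second sequence of rounds, in which $L$ is halved.

\begin{lem}\label{outer}
Let $A\subset B^n$ be nonempty and compact, let $r_1=r(A+\ee B^n)$, and let $E_0=A+(\ee-\eta)B^n$. There is an $r\in[r_1,r_1+\eta]$ such that if $J$ is the outer defect at radius $r$ and $m\ge CnM$, then $J(T_mE_0)\le e^{-L_0}$ with probability at least $1-2\eta$.
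\end{lem}

\begin{proof}
Note that $\ee\le r_1\le2$. For $L\ge0$, let $J_L$ be the outer defect at radius $r_1e^{L/n}$. With $\tau(x)=(\|x\|/r_1)^n$,
$$J_L(E)=e^{-2L}r_1^{-n}\int_E(\tau-e^L)^+\,dV.$$
For $0\le L'\le L$, we have $(\tau-e^{L'})^+\le(\tau-e^L)^++e^L1_{\{\tau>1\}}$. Consequently, if $V(E)\le r_1^n$, then
\begin{align}
J_{L/2}(E)&\le e^LJ_L(E)+1,\label{half}\\
J_0(E)&\le e^{2L}J_L(E)+e^Lr_1^{-n}V(E\setminus r_1B^n).\label{zero}
\end{align}

If $\rho\theta\in\di E_0$, then $\rho\le2$, and by Lemma~\ref{smoothing}, the segment from $\rho\theta$ to $(\rho+\eta)\theta$ lies in $\di(A+\ee B^n)$. This set has volume $r_1^n$, and $(\rho+\eta)^n-\rho^n\ge n\eta\rho^{n-1}\ge\eta\rho^n$. It follows that for every $\di$,
$$\sigma(\{\theta:\rho\theta\in\di E_0\})\le\eta^{-1}(r_1/\rho)^n.$$
If $L\ge L_0$ and $\rho\ge r_1e^{L/n}$, the right-hand side is at most $e^{M-L}\le e^{-L/2}$. Thus Lemma~\ref{onestep} applies to $J_L$, with $L/2$ in place of $L$, at every step.

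Suppose that the current image $E$ of $E_0$ satisfies $J_L(E)\le2$, where $L\ge L_0$. After $k=\lceil6\max\{L,2n\}/c_0\rceil$ further steps, $\E J_L(T_kE)\le2e^{-6L}\le e^{-5L}$. Except with probability at most $e^{-L}$, we therefore have $J_L(T_kE)\le e^{-4L}$. By \eqref{half}, this implies that $J_{L/2}(T_kE)\le2$.

Let $i\ge0$ be the least integer such that $2^iL_0\ge nM$. Then $2^iL_0\le2nM$ and $i\le CM$. For $L=2^iL_0$, the radius $r_1e^{L/n}$ is at least $\ee/\eta\ge2$, so $J_L(E_0)=0$. Carry out the round just described for $L=2^iL_0,2^{i-1}L_0,\dots,L_0$ in turn. The total number of steps is at most $C(2^iL_0+n(i+1))\le CnM$, and the probability of a failure is at most $\sum_{j\ge0}e^{-2^jL_0}\le\eta$. Hence, for $m\ge CnM$, with probability at least $1-\eta$,
\begin{equation}\label{seed}
J_{L_0}(T_mE_0)\le e^{-4L_0}.
\end{equation}

If $L_0=\eta^3n$, we take $r=r_1e^{L_0/n}=r_1e^{\eta^3}\le r_1+\eta$, and \eqref{seed} gives the result. Otherwise, we take $r=r_1$. By Lemma~\ref{start} with $E=A+\ee B^n$, we have $V(T_mE_0\setminus r_1B^n)\le\eta^{13}r_1^n$ with probability at least $1-\eta$. When this and \eqref{seed} both hold, \eqref{zero} yields $J_0(T_mE_0)\le\eta^{12}+\eta^7\le e^{-L_0}$.
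\end{proof}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $n\ge2$, let $0<\ee\le1/2$, and let $A\subset B^n$ be nonempty and compact. If $m\ge Cn\log(1/\ee)$, then with probability at least $1-\ee$, both
\begin{equation}\label{mainouter}
T_mA\subset\bigl(r(A+\ee B^n)+\ee\bigr)B^n
\end{equation}
and
\begin{equation}\label{maininner}
\{x:\|x\|\le r(A)-\ee\}\subset T_m(A+\ee B^n).
\end{equation}
\end{thm}

\begin{proof}
The conclusion becomes stronger as $\ee$ decreases. Replacing $\ee$ by $\ee^{10}$, we may assume that $\ee\le10^{-3}$. Let $r_1=r(A+\ee B^n)$. If $r(A)<\ee$, then \eqref{maininner} is vacuous, so in proving it we assume that $r(A)\ge\ee$.

Suppose first that $n\ge3$. For \eqref{mainouter}, use the outer defect at the radius $r\le3$ supplied by Lemma~\ref{outer}, and let
$$E_j=A+(\ee-(j+1)\eta)B^n,\qquad j=0,\dots,N.$$
Consecutive pairs are nested. Apply Lemma~\ref{outer}, and then apply Lemma~\ref{doubling} to the images of the $E_j$, using the subsequent directions. With probability at least $1-4\eta$, we obtain $J(T_mE_N)\le\eta^{4n}$.

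If some $x\in T_mA$ had $\|x\|>r+2\eta$, then Lemma~\ref{smoothing} would give $B(x,\eta)\subset T_mE_N$. On this ball, $w\ge(1+\eta/r)^n-1\ge\eta$. Thus $J(T_mE_N)\ge3^{-n}\eta^{n+1}>\eta^{4n}$, a contradiction. Since $r+2\eta\le r_1+\ee$, this proves \eqref{mainouter}.

For \eqref{maininner}, use the inner defect at radius $r=r(A)$, and let $E_j=A+(j+1)\eta B^n$. By Lemmas~\ref{inner} and~\ref{doubling}, $J(T_mE_N)\le\eta^{4n}$ with probability at least $1-3\eta$. Suppose that $\|x\|\le r-\ee$ and $x\notin T_m(A+\ee B^n)$. By Lemma~\ref{smoothing}, $B(x,\eta)$ does not meet $T_mE_N$. On this ball, $w\ge r/(r-\eta)-1\ge\eta$, so $J(T_mE_N)\ge\eta^{n+1}$, again a contradiction. As $7\eta\le\ee$, the theorem is proved for $n\ge3$.

Let $n=2$. By Lemma~\ref{start}, with probability at least $1-2\eta$, the sets $T_m(A+\ee B^2)\setminus r_1B^2$ and $A^\#\setminus T_mA$ each have volume at most $4\eta^{13}<\ee^2$. (The second is needed only when $r(A)\ge\ee$.) By Lemma~\ref{smoothing}, a point $x$ violating \eqref{mainouter} or \eqref{maininner} would force $B(x,\ee)$ to lie in the first or the second set, respectively. This is impossible, since $V(B(x,\ee))=\ee^2$.
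\end{proof}

The number of symmetrizations in Theorem~\ref{main} has the correct order in both $n$ and $\ee$, even for balls.

\begin{ex}\label{sharp}
{\rm Let $\ee<1/4$ and let $A=B(x_0,1/2)$, where $\|x_0\|=1/2$. Then $T_mA=B(x_m,1/2)$, where $x_k=x_{k-1}|u_k^\perp$. The ratios $\|x_k\|^2/\|x_{k-1}\|^2\le1$ have the beta distribution with parameters $(n-1)/2$ and $1/2$. If $\Psi=\Gamma'/\Gamma$, which is increasing, then
$$2\,\E\log\frac{\|x_{k-1}\|}{\|x_k\|}=\Psi\left(\frac n2\right)-\Psi\left(\frac{n-1}2\right)\le\Psi\left(\frac{n+1}2\right)-\Psi\left(\frac{n-1}2\right)=\frac2{n-1}.$$
Inclusion \eqref{mainouter} forces $\|x_m\|\le2\ee$, that is, $\log(\|x_0\|/\|x_m\|)\ge\log(1/(4\ee))$. By Markov's inequality, it can hold with probability at least $1/2$ only if
$$m\ge\frac{n-1}2\log\frac1{4\ee}.\qed$$}
\end{ex}

\section{Convex bodies and continuous functions}

We can now prove Klartag's conjecture \eqref{intro2}.

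\begin{cor}\label{convex}
Let $n\ge2$, let $0<\ee\le1/2$, and let $K\subset\R^n$ be a convex body with the same volume as $B^n$. There is a composition $\di$ of at most $Cn\log(1/\ee)$ Steiner symmetrizations such that
$$(1-\ee)B^n\subset\di K\subset(1+\ee)B^n.$$
\end{cor}

\begin{proof}
Let $K'$ be as in Proposition~\ref{KM}. Put $A=K'/c_2\subset B^n$ and $\ee'=c_1\ee/(2c_2)$. Then $r(A)=1/c_2$, and since $A$ is convex and contains $(c_1/c_2)B^n$,
$$A+\ee'B^n\subset(1+\ee/2)A.$$
By Theorem~\ref{main}, there are $m\le Cn\log(1/\ee)$ directions for which \eqref{mainouter} and \eqref{maininner} hold with $\ee'$ in place of $\ee$. Multiply these inclusions by $c_2$ and use $c_2\ee'\le\ee/2$. This gives
$$T_mK'\subset(1+\ee)B^n\quad\text{and}\quad(1-\ee/2)B^n\subset(1+\ee/2)T_mK'.$$
The second inclusion implies that $(1-\ee)B^n\subset T_mK'$. In all, $3n+m$ symmetrizations have been used.
\end{proof}

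Let $f:\R^n\to[0,\infty)$ be continuous with compact support, and let $A_t=\{x:f(x)\ge t\}$. Its symmetrals and its symmetric decreasing rearrangement are given by
$$T_mf(x)=\sup\{t:x\in T_mA_t\}\quad\text{and}\quad f^\#(x)=\sup\{t:x\in A_t^\#\},$$
where $0<t\le\max f$ and $\sup\emptyset=0$. Its modulus of continuity is
$$\omega_d(f)=\sup\{|f(x)-f(y)|:\|x-y\|\le d\}.$$

\begin{cor}\label{functions}
Let $f\ge0$ be continuous and supported in $B^n$, and let $0<\ee\le1/2$. If $m\ge Cn\log(1/\ee)$, then with probability at least $1-\ee$,
\begin{equation}\label{uniform}
\|T_mf-f^\#\|_\infty\le3\,\omega_\ee(f).
\end{equation}
In particular, if $f$ has Lipschitz constant $1$, then $\E\|T_mf-f^\#\|_\infty\le4e^{-m/(Cn)}$ for all $m$.
\end{cor}

\begin{proof}
We may assume that $\omega=\omega_\ee(f)>0$. Since $f$ vanishes on $S^{n-1}$, we have $\max f\le2\omega/\ee$. Hence at most $2/\ee$ of the sets $F_k=A_{k\omega}$, $k\ge1$, are nonempty. Apply Theorem~\ref{main} to each of these, with $\ee^3$ in place of $\ee$. With probability at least $1-2\ee^2\ge1-\ee$, all of them satisfy \eqref{mainouter} and \eqref{maininner}.

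If $k\ge2$ and $F_k\neq\emptyset$, then $F_k+\ee B^n\subset F_{k-1}$, so $r(F_k)+\ee\le r(F_{k-1})$ by the Brunn-Minkowski inequality. For $k\ge3$ with $F_k\ne\emptyset$, it follows that
$$T_mF_k\subset(r(F_{k-1})+\ee)B^n\subset F_{k-2}^\#$$
and
$$F_k^\#\subset(r(F_{k-1})-\ee)B^n\subset T_m(F_{k-1}+\ee B^n)\subset T_mF_{k-2}.$$
Thus, if $k\ge3$ and one of $T_mf(x)$ and $f^\#(x)$ exceeds $k\omega$, the other is at least $(k-2)\omega$. This proves \eqref{uniform}.

If $f$ has Lipschitz constant $1$, then $\omega_\ee(f)\le\ee$, and $\|T_mf-f^\#\|_\infty\le\max f\le1$ always. Let $\ee=e^{-m/(Cn)}$. If $\ee\le1/2$, then \eqref{uniform} shows that the expectation is at most $3\ee+\ee$. Otherwise the asserted bound is trivial.
\end{proof}

\end{document}
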